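# Hadwiger's covering conjecture up to a linear factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every convex body in $\mathbb R^d$ can be covered by $O(d\,2^d)$ translates of its interior. Hadwiger's conjecture asserts that $2^d$ translates suffice. The best previous bound, due to Gorodzha, was $(1+o(1))\,2^d d\log d$. For centrally symmetric bodies, that bound goes back to Rogers' covering theorem of 1957.

## 1. Introduction

A *convex body* is a compact convex subset of $\mathbb R^d$ with nonempty interior. We write $|A|$ for the volume of $A$. Let $N(K)$ be the least number of translates of $\operatorname{int}K$ needed to cover the convex body $K$. This is also the least number of smaller positive homothets of $K$ that cover $K$, and it equals the illumination number of $K$. Hadwiger [6] conjectured that $N(K)\le 2^d$, a value attained by the cube.

### Previous results

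Rogers' covering theorem [11] gives (see [13])
$$N(K)\le \frac{|K-K|}{|K|}\,(d\log d+d\log\log d+5d).$$
The right side is $(1+o(1))\,2^d d\log d$ for centrally symmetric $K$. In general it is $O(4^d\sqrt d\log d)$, by the Rogers–Shephard inequality [12].

Huang, Slomka, Tkocz and Vritsiou [7] improved the general bound to $4^de^{-c\sqrt d}$. Campos, van Hintum, Morris and Tiba [3] proved $N(K)\le 4^d\exp(-cd/L_K^2)$, where $L_K$ is the isotropic constant. With the solution of the slicing problem by Klartag and Lehec [8], this gives $N(K)\le(4-c)^d$ for large $d$.

In September 2026, Gorodzha [5] proved the fractional version of Hadwiger's conjecture and obtained
$$N(K)\le 2^d\big(d\log d+d\log\log d+O(d)\big) \tag{1}$$
for every convex body. To our knowledge, (1) is the best known asymptotic bound, and no bound of smaller order was known even for the class of centrally symmetric bodies.

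### New results

We remove the logarithm from (1).

**Theorem 1.** *Every convex body $K\subset\mathbb R^d$ satisfies*
$$N(K)\le C\,d\,2^d,\qquad C=2^{12}.$$

We have not optimised $C$, so this improves on (1) only in large dimensions. Theorem 1 is the case $T=K$ of the following result.

**Theorem 2.** *Let $K,T\subset\mathbb R^d$ be convex bodies. Then $K$ can be covered by at most*
$$2^{12}\,d\,\frac{|K+T|}{|T|}$$
*translates of the interior of $\frac12(K+T)$.*

**Corollary 3.**

*(i) For $d\ge4$, every convex body $K\subset\mathbb R^d$ can be covered by at most $e^2Cd\,2^d$ translates of $(1-\frac1d)K$.*

*(ii) In any $d$-dimensional normed space, every bounded set of positive diameter can be partitioned into at most $Cd\,2^d$ sets of smaller diameter.*

*Proof.* For (i), take $T=(1-\frac2d)K$. Then $|K+T|/|T|=2^d(1+\frac1{d-2})^d\le e^22^d$. For (ii), apply Theorem 1 to the closed convex hull of the set, inside its affine hull, to cover it by smaller homothets. ∎

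Bounds of order $2^dd\log d$ for (i) and (ii) appear in [5] and [16] respectively.

### Outline of the proof

The factor $d\log d$ in (1) is the logarithm of the size of a net of $K$ at scale roughly $1/d$. We work with much smaller nets, in three steps.

1. We construct an explicit fractional covering measure and assign a level $j\ge0$ to each point of $K$. A point of level $j$ receives weight at least $2^{j-5}$, and this weight is stable under small perturbations. The point is also a "$2^{j+1}$-sharp" corner of $K$ (Sections 2 and 3).
2. We show that the $R$-sharp points have an $\varepsilon$-net of size $O(R^2/\varepsilon)^d$ (Section 4).
3. We show that a random family of translates covers an entire ball of this net, at the cost of a factor $2^d$ in the failure probability. The translates do not have to be shrunk (Section 5).

At level $j$ the union bound then costs $e^{O((j+1)d)}$, while the available weight is of order $2^j$. Oversampling the fractional cover by a factor $O(d)$ therefore handles all levels at once.

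### Classical tools

Write $Q^\circ$ for the polar of $Q$. Besides standard facts from convexity [14], we use the following volume estimates.

**(F1)** (Rogers–Shephard [12].) Every convex body $A$ satisfies $|A-A|\le\binom{2d}{d}|A|\le4^d|A|$.

**(F2)** (Stein [15].) Every convex body $A$ contains a translate of an origin-symmetric convex body of volume at least $2^{-d}|A|$.

**(F3)** Any two origin-symmetric convex bodies $Q,B$ satisfy $|Q||Q^\circ|\le2^d|B||B^\circ|$.

To see (F3), note that the Blaschke–Santaló inequality gives $|Q||Q^\circ|\le\pi^d/\Gamma(\frac d2+1)^2$. Kuperberg's form [9] of the Bourgain–Milman inequality [2] gives $|B||B^\circ|\ge\pi^d/d!$. Finally, $d!\le2^d\,\Gamma(\frac d2+1)^2$.

## 2. A norm and a covering measure

Fix $K$ and $T$ as in Theorem 2. After scaling both bodies we may assume $|T|=1$. Put
$$V=|K+T|\ge1,\qquad U_z=\operatorname{int}(K+T)-2z\quad(z\in\mathbb R^d).$$
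We have $u\in U_x$ if and only if $x\in\operatorname{int}\frac12(K+T)-\frac u2$. So it suffices to find a set of at most $2^{12}dV$ points that meets $U_x$ for every $x\in K$.

Define a norm by
$$\|v\|=\frac12\int_{\partial T}|\langle v,n_T(p)\rangle|\,dS(p),$$
where $n_T$ is the outer unit normal and $dS$ is surface measure. By Cauchy's projection formula, if $\theta$ is a Euclidean unit vector, then $\|\theta\|$ is the $(d-1)$-dimensional volume of the projection of $T$ onto $\theta^\perp$. Let $B$ be the closed unit ball of this norm. All distances below refer to this norm.

The following estimate is standard.

**Lemma 4.** *The function $g(v)=|T\cap(T+v)|$ satisfies $1-\|v\|\le g(v)\le e^{-\|v\|}$.*

*Proof.* Let $\theta$ be a Euclidean unit vector and let $P$ be the projection of $T$ onto $\theta^\perp$. For $p\in P$, let $\ell(p)$ be the length of the chord of $T$ over $p$. For $s\ge0$,
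$$g(s\theta)=\int_P(\ell(p)-s)_+\,dp\ge1-s\|\theta\|.$$
Since $\ell>0$ almost everywhere on $P$, the right derivative of $g(s\theta)$ at $s=0$ equals $-\|\theta\|$. The function $g=\mathbf 1_T*\mathbf 1_{-T}$ is log-concave and $g(0)=1$. Hence $g(s\theta)\le e^{-s\|\theta\|}$. ∎

Gorodzha's argument [5] rests on the fact that $T$ and $-T$ have the same covariogram $g$. The next lemma is a dual form of that idea. It also gives information at points outside $K$, which we will need.

**Lemma 5.** *There is a measurable function $h:\mathbb R^d\to[0,\infty)$ with $\int h^2=V$ such that*
$$\int_{T-z}h\ \ge\ 1-\operatorname{dist}(z,K)\qquad\text{for all }z\in\mathbb R^d.$$

*Proof.* Let $f=\mathbf 1_T$ and $F=\mathbf 1_{K+T}$, and write $\hat f(\xi)=\int f(u)e^{-2\pi i\langle u,\xi\rangle}du$. The function $\hat f$ is real-analytic and not identically zero, so it is nonzero almost everywhere. Define $G\in L^2(\mathbb R^d)$ by
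$$\hat G=\overline{\hat F}\cdot\hat f\Big/\,\overline{\hat f}.$$
Then $|\hat G|=|\hat F|$ almost everywhere, so $\int|G|^2=V$. By Plancherel's theorem, for every $z$,
$$\int_{T-z}\overline G=\int e^{2\pi i\langle z,\xi\rangle}\hat f\;\overline{\hat G}\,d\xi=\int\hat F\;\overline{e^{-2\pi i\langle z,\xi\rangle}\hat f}\,d\xi=|(K+T)\cap(T+z)|.$$
Put $h=|G|$. For each $y\in K$ we have $T+y\subset K+T$, so Lemma 4 gives
$$\int_{T-z}h\ge g(z-y)\ge1-\|z-y\|.\qquad∎$$

Our points will be sampled from the measure $h^2\,du$.

## 3. Levels and sharp points

For $x,y\in K$, define
$$\varphi_{x,y}(u)=\int_0^1\mathbf 1_{T-x+s(y-x)}(u)\,ds.$$
Then $0\le\varphi_{x,y}\le1$ and $\int\varphi_{x,y}=1$.

**Lemma 6.** *Let $x,y\in K$ and $\varphi=\varphi_{x,y}$.*

*(a) $\|y-x\|\int\varphi^2\le2$.*

*(b) If $\operatorname{dist}(2x-y,K)\le1$, then $\int h\varphi\ge\frac12$.*

*(c) For every $z\in\mathbb R^d$, we have $\int_{\mathbb R^d\setminus U_z}\varphi\le2\|z-x\|$.*

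*Proof.* Put $t=y-x$.

(a) We may assume $t\ne0$. By Lemma 4,
$$\int\varphi^2=\int_0^1\!\!\int_0^1g\big((s-s')t\big)\,ds\,ds'\le\int_{\mathbb R}e^{-|r|\,\|t\|}\,dr=\frac2{\|t\|}.$$

(b) The function $\operatorname{dist}(\cdot,K)$ is convex, vanishes at $x$, and is at most $1$ at $x-t$. So $\operatorname{dist}(x-st,K)\le s$ for $0\le s\le1$. Lemma 5 with $z=x-st$ gives $\int h\varphi\ge\int_0^1(1-s)\,ds=\frac12$.

(c) Put $y_s=x+st\in K$. Then $T-x+st=T+y_s-2x$, and $\operatorname{int}T+y_s-2z\subset U_z$. Hence
$$|(T-x+st)\setminus U_z|\le1-g\big(2(x-z)\big)\le2\|x-z\|.$$
Now integrate over $s$. ∎

For integers $j\ge0$ and $x,y\in K$, put
$$a_j(x,y)=\int\min\big(h^2,\,16^j\varphi_{x,y}\big).$$
The truncation allows us to control perturbations of $x$ through Lemma 6(c).

**Definition.** Let $x\in K$.

- The point $x$ is *$j$-rich* if $a_j(x,y)\ge2^{j-5}$ for some $y\in K$.
- The point $x$ is *$R$-sharp* if every $y\in K$ with $\operatorname{dist}(2x-y,K)\le1$ satisfies $\|y-x\|\le R$.

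**Proposition 7.** *For each $x\in K$ there is a largest integer $j\ge0$ such that $x$ is $j$-rich. For this $j$, the point $x$ is $2^{j+1}$-sharp.*

We call this integer the *level* of $x$.

*Proof.* Let $J\ge0$ be an integer, and suppose that $x$ is not $i$-rich for any $i\ge J$. We claim that for every $y\in K$, the function $\varphi=\varphi_{x,y}$ satisfies
$$\int h\varphi\le\frac14+\Big(2^{J-5}\int\varphi^2\Big)^{1/2}. \tag{2}$$

The set $\{\varphi>0\}$ is covered by the sets
$$E=\{h^2\le16^J\varphi\},\qquad E_i=\{16^i\varphi<h^2\le16^{i+1}\varphi\}\quad(i\ge J).$$
We have $\int_Eh^2\le a_J(x,y)<2^{J-5}$. By Cauchy–Schwarz, $\int_Eh\varphi$ is therefore at most the second term on the right of (2).

On $E_i$ we have $h\le4^{i+1}$, because $\varphi\le1$. Also $16^i\int_{E_i}\varphi\le a_i(x,y)<2^{i-5}$. Thus
$$\sum_{i\ge J}\int_{E_i}h\varphi\le\sum_{i\ge0}4^{i+1}\,16^{-i}\,2^{i-5}=\sum_{i\ge0}2^{-i-3}=\frac14.$$
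This proves (2).

Suppose that $x$ is not $i$-rich for any $i\ge0$. Then (2) with $J=0$ and $y=x$, together with Lemma 6(b), gives $\frac12\le\frac14+2^{-5/2}$, which is false. On the other hand, $a_i(x,y)\le V$ for all $i$ and $y$, so $x$ is $i$-rich for only finitely many $i$. Hence the largest such integer $j$ exists.

Now let $y\in K$ satisfy $\operatorname{dist}(2x-y,K)\le1$. Lemma 6(b) and (2) with $J=j+1$ give
$$\frac1{16}\le2^{j-4}\int\varphi_{x,y}^2.$$
So $\int\varphi_{x,y}^2\ge2^{-j}$, and Lemma 6(a) gives $\|y-x\|\le2^{j+1}$. ∎

## 4. Sharp points have small nets

The next proposition holds for any convex body and any norm. The idea is that a sharp point has a large set of approximate outer normals, and there is room for only a few disjoint such sets. The packing argument is in the spirit of the Macbeath-region coverings of Ewald, Larman and Rogers [4], and of their combination with volume products by Arya, da Fonseca and Mount [1].

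**Proposition 8.** *Let $R\ge1$ and $0<\varepsilon\le1$, and let $S$ be any set of $R$-sharp points of $K$. Then there is a set $\Lambda\subset S$ with*
$$S\subset\Lambda+\varepsilon B\qquad\text{and}\qquad\#\Lambda\le\big(2^{15}R^2/\varepsilon\big)^d.$$

*Proof.* For $x\in S$, put $P_x=\operatorname{conv}\big(B\cup(K-x)\big)$ and
$$D_x=P_x^\circ=\{n\in B^\circ:\ \langle n,y-x\rangle\le1\text{ for all }y\in K\}.$$

*Step 1: $D_x$ is large.* Let $v\in P_x\cap(-P_x)$. Both $B$ and $K-x$ are convex and contain $0$, so $P_x\subset(K-x)+B$. We can therefore write
$$v=y-x+b,\qquad-v=y'-x+b'$$
with $y,y'\in K$ and $b,b'\in B$. Adding these equations gives $y+y'-2x+b+b'=0$, and hence
$$2x-\frac{x+y}2=\frac{x+y'}2+\frac{b+b'}2\in K+B.$$
Apply the sharpness of $x$ to the point $\frac{x+y}2\in K$. It gives $\|y-x\|\le2R$, so $\|v\|\le2R+1\le3R$.

Thus $P_x\cap(-P_x)\subset3RB$. Taking polars and using $0\in D_x$, we get
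$$\frac1{3R}B^\circ\subset\operatorname{conv}\big(D_x\cup(-D_x)\big)\subset D_x-D_x.$$
By (F1), $|D_x|\ge(12R)^{-d}|B^\circ|$. By (F2), there are a point $n_x$ and an origin-symmetric convex body $Q_x$ with
$$n_x+Q_x\subset D_x,\qquad|Q_x|\ge(24R)^{-d}|B^\circ|. \tag{3}$$
The symmetric convex set $B^\circ$ contains both $n_x+Q_x$ and $-n_x+Q_x$, so it contains $Q_x$. This inclusion, together with (3) and (F3), gives
$$B\subset Q_x^\circ,\qquad|Q_x^\circ|\le(48R)^d|B|. \tag{4}$$

*Step 2: a coarse cover of $S$.* Each set $W_x=n_x+\frac12Q_x$ lies in $B^\circ$ and has volume at least $(48R)^{-d}|B^\circ|$. Choose a maximal family $x_1,\dots,x_m\in S$ for which the sets $W_{x_i}$ are pairwise disjoint. Then $m\le(48R)^d$.

Let $x\in S$. By maximality, there are an index $i$ and a point $n\in W_x\cap W_{x_i}$. Since $n\in D_x$ and $x_i\in K$,
$$\langle n,x_i-x\rangle\le1.$$
For every $q\in Q_{x_i}$ we have $n+\frac q2\in n_{x_i}+Q_{x_i}\subset D_{x_i}$. Since $x\in K$,
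$$\big\langle n+\tfrac q2,\,x-x_i\big\rangle\le1.$$
Adding the two inequalities gives $\langle q,x-x_i\rangle\le4$ for all $q\in Q_{x_i}$. Therefore
$$S\subset\bigcup_{i=1}^m\big(x_i+4Q_{x_i}^\circ\big).$$

*Step 3: the net.* Let $\Lambda\subset S$ have pairwise distances greater than $\varepsilon$. The balls $c+\frac\varepsilon2B$ with $c\in\Lambda$ are disjoint. By Step 2 and (4), they lie in $\bigcup_i(x_i+\frac92Q_{x_i}^\circ)$. Comparing volumes and using (4) again,
$$\#\Lambda\le m\,(9/\varepsilon)^d(48R)^d\le\big(9\cdot48^2R^2/\varepsilon\big)^d\le\big(2^{15}R^2/\varepsilon\big)^d.$$
A maximal such set $\Lambda$ satisfies $S\subset\Lambda+\varepsilon B$. ∎

## 5. Covering a whole ball at once

Since $\operatorname{int}(K+T)$ is convex,
$$U_{x+w}\cap U_{x-w}\subset U_x\qquad\text{for all }x,w\in\mathbb R^d. \tag{5}$$
So a point outside $U_x$ lies outside $U_z$ for at least half of the points $z$ in any ball centred at $x$. This lets us replace a supremum over $x$ by an integral over $z$. A similar comparison, between a linear classifier and its random perturbations, is used in PAC-Bayesian learning theory [10].

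We use Poisson point processes with finite, absolutely continuous intensities. If $\Pi$ has intensity $\lambda(u)\,du$ and $\omega\ge0$ is bounded and measurable, then
$$\mathbb E\prod_{u\in\Pi}\omega(u)=\exp\Big(\int(\omega-1)\lambda\Big). \tag{6}$$

**Lemma 9.** *Let $\rho\ge0$ be integrable and put $a=\int\rho$. Let $c\in\mathbb R^d$ and $\varepsilon,L>0$, and suppose that*
$$\int_{\mathbb R^d\setminus U_z}\rho\le\frac a8\qquad\text{for all }z\in c+2\varepsilon B.$$
*If $\Pi$ is a Poisson process with intensity at least $L\rho$, then*
$$\mathbb P\big(\Pi\cap U_x=\emptyset\text{ for some }x\in c+\varepsilon B\big)\le2^d\exp\Big(-\frac5{16}La\Big).$$

*Proof.* Given the number of points of $\Pi$, the event is a closed condition on their positions, so it is measurable. Deleting points can only make it more likely. By thinning, we may therefore assume that the intensity is exactly $L\rho$.

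Let $\omega_z(u)=\frac12$ for $u\in U_z$ and $\omega_z(u)=2$ otherwise. Put
$$\Phi(z)=\prod_{u\in\Pi}\omega_z(u),\qquad I=\int_{c+2\varepsilon B}\Phi(z)\,dz.$$
For $z\in c+2\varepsilon B$, formula (6) gives
$$\mathbb E\,\Phi(z)\le\exp\Big(L\Big(\frac a8-\frac12\cdot\frac{7a}8\Big)\Big)=e^{-5La/16}.$$
Hence $\mathbb E\,I\le2^d\,|\varepsilon B|\,e^{-5La/16}$.

Suppose that $\Pi\cap U_x=\emptyset$ for some $x\in c+\varepsilon B$. By (5), we have $\omega_{x+w}(u)\,\omega_{x-w}(u)\ge1$ for all $u\in\Pi$ and all $w$. Thus $\Phi(x+w)\Phi(x-w)\ge1$, and so $\Phi(x+w)+\Phi(x-w)\ge2$. Since $x+\varepsilon B\subset c+2\varepsilon B$ and $B=-B$,
$$I\ge\int_{\varepsilon B}\frac{\Phi(x+w)+\Phi(x-w)}2\,dw\ge|\varepsilon B|.$$
The lemma now follows from Markov's inequality. ∎

## 6. Proof of Theorem 2

Let $L=2^{11}d$, and let $\Pi$ be a Poisson process with intensity $Lh^2$.

For $j\ge0$, let $S_j$ be the set of points of $K$ of level $j$, and put $\varepsilon_j=2^{-3j-10}$. By Proposition 7, the sets $S_j$ partition $K$, and every point of $S_j$ is $2^{j+1}$-sharp. Proposition 8 gives sets $\Lambda_j\subset S_j$ with $S_j\subset\Lambda_j+\varepsilon_jB$ and
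$$\#\Lambda_j\le\big(2^{15}\cdot2^{2j+2}\cdot2^{3j+10}\big)^d=2^{(27+5j)d}.$$

Fix $c\in\Lambda_j$. Since $c$ is $j$-rich, there is $y\in K$ such that the function
$$\rho=\min\big(h^2,\,16^j\varphi_{c,y}\big)$$
has integral $a\ge2^{j-5}$. For $z\in c+2\varepsilon_jB$, Lemma 6(c) gives
$$\int_{\mathbb R^d\setminus U_z}\rho\le16^j\cdot4\varepsilon_j=2^{j-8}\le\frac a8.$$
Also $\rho\le h^2$, so Lemma 9 applies. As $\frac5{16}La\ge20\cdot2^jd$, it gives
$$\mathbb P\big(\Pi\cap U_x=\emptyset\text{ for some }x\in c+\varepsilon_jB\big)\le2^d\exp(-20\cdot2^jd).$$

Now sum over all $j$ and all $c\in\Lambda_j$. Using $2^j\ge1+j$ and $2^{28}e^{-20}<0.56$, we obtain
$$\mathbb P\big(\Pi\cap U_x=\emptyset\text{ for some }x\in K\big)\le\sum_{j\ge0}\Big(2^{28+5j}e^{-20\cdot2^j}\Big)^d\le2^{28}e^{-20}\sum_{j\ge0}\big(32e^{-20}\big)^j<0.6.$$

The number of points of $\Pi$ is Poisson with mean $LV\ge2^{11}$. By Chebyshev's inequality,
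$$\mathbb P(\#\Pi>2LV)\le\frac1{LV}\le2^{-11}.$$

So with positive probability, $\Pi$ has at most $2LV=2^{12}dV$ points and meets $U_x$ for every $x\in K$. For such a realisation,
$$K\subset\bigcup_{u\in\Pi}\Big(\operatorname{int}\tfrac12(K+T)-\tfrac u2\Big).$$
This proves Theorem 2, and hence Theorem 1. ∎
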